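# Competing Sexual Species Cycle for Every Pair of Boolean Phenotypes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Piliouras and Schulman modelled two sexual species in zero-sum competition, each with a phenotype that is a Boolean function of its genes. They showed that almost every orbit of the replicator dynamics is periodic, provided that all fixed points are isolated. We remove this proviso. Almost every orbit is periodic for *every* pair of nonconstant phenotype functions, with any number of genes and of alleles.

The proof shows that in every finite potential game, almost every replicator trajectory converges to a face on which the potential is constant. To handle degenerate equilibria, we prove that convergent trajectories of real analytic gradient fields do not oscillate. This is the Euclidean case of a conjecture of Moussu and Kurdyka.

## 1 Introduction

Under weak selection, the genes of a sexual species behave like players who learn in a game with a common payoff [16, 18]. In a fixed generic environment, this process almost always ends in a monoculture [18]. Piliouras and Schulman [20] proposed that competition between two species preserves diversity by making both populations cycle.

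**Class of Games:** Each species has two phenotypes, determined from the genotype by a Boolean function, $f$ for one species and $g$ for the other. The phenotypes play a $2\times2$ zero-sum game whose unique equilibrium $(p,q)$ is fully mixed.

**Dynamics:** Every gene follows the replicator equation. The main theorem of [20] treats two alleles per gene. It states that almost all orbits are periodic if all fixed points are isolated.

This hypothesis is very restrictive. With $n$ and $m$ genes, the states whose phenotype frequencies are $(p,q)$ form a set of fixed points of dimension $n+m-2$. The proof in [20] needs isolation only for the flow of each species on its own. Even that forces $f$ to change along every edge of the cube, so $f$ must be parity or its negation. Parity in turn has non-isolated fixed points once $n\ge3$. We show that no such hypothesis is needed.

**Theorem 1:** For all nonconstant $f$ and $g$, and any numbers of genes and alleles, almost every initial condition is periodic. (See Theorem 3.7.)

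The functions must be nonconstant, and "almost every" cannot be replaced by "every" (Section 3.5). The number of phenotypes cannot be raised either. Rabani, Schulman and Sinclair [21] give a three-phenotype game in which almost every orbit comes arbitrarily close to monocultures.

The difficulty is that a species may get stuck at a mixed state where no single gene can improve its phenotype. In the related hidden bilinear games of Flokas, Vlatakis-Gkaragkounis and Piliouras [9], periodicity is proved for "safe" initial conditions, and the others can have positive measure. For genes we rule this out.

**Theorem 2:** In every finite potential game, almost every replicator trajectory converges to a point such that the potential is constant on the face spanned by its support. (See Theorem 3.3.)

The linearization argument of Kleinberg, Piliouras and Tardos [12] excludes equilibria that are not weakly stable. It says nothing about points such as $(\frac12,\frac12,\frac12,0)$ for parity, where the linearization vanishes. Achour, Hryniewicz and Westdickenberg [1] treat degenerate saddles under conditions on the leading Taylor term. We allow arbitrary degeneracy by means of the following result.

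**Theorem 3:** A convergent trajectory of the Euclidean gradient of a real analytic function eventually stays inside, or eventually stays outside, any given subanalytic set. (See Theorem 3.2.)

This is the non-oscillation conjecture of Moussu, Conjecture (F) in Kurdyka [13], for the Euclidean metric. It strengthens Thom's gradient conjecture, which was proved by Kurdyka, Mostowski and Parusiński [14]. Do, Jentzen and Kuckuck [6] recently extended Thom's conjecture to all o-minimal structures, and they list non-oscillation as open. Low-dimensional cases appear in [10, 23].

**Structure of the paper:** Section 2 sets up the model. Section 3 derives Theorems 1 and 2 from Theorem 3. Section 4 treats time averages, and Section 5 concludes. Appendix A proves Theorem 3. Appendix B states the standard facts (B1)–(B6) that we use.

## 2 Preliminaries

**Notation:** A dot denotes a time derivative, and "eventually" means for all large $t$. The letters $C$ and $\kappa$ denote positive real constants that may change from line to line. Fixed points count as periodic.

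**The Game between the Species:** Gene $i$ of species $A$ has a finite set $S_i$ of alleles, with frequencies $x_i=(x_{i\gamma})\in\Delta(S_i)$. The phenotype is a map $f:\prod_{i=1}^nS_i\to\{0,1\}$. We write $f(x)$ for its mean under the product distribution $x$, and $f_{i\gamma}=f(\gamma,x_{-i})$. Species $B$ has state $y$ and phenotype $g$.

The phenotypes play a zero-sum game $U$ with a unique equilibrium, in which phenotype $1$ has probabilities $p,q\in(0,1)$. The expected payoff to $A$ is then
$$u=\operatorname{val}(U)+\alpha(f-p)(g-q),\qquad\alpha\ne0.$$

**Replicator Dynamics:** The system $\Phi$ is
$$\dot x_{i\gamma}=\alpha(g-q)\,x_{i\gamma}(f_{i\gamma}-f),\qquad \dot y_{j\gamma}=-\alpha(f-p)\,y_{j\gamma}(g_{j\gamma}-g).$$
For a real function $F$ on $\prod_iS_i$, extended multilinearly, we also consider
$$\dot x_{i\gamma}=x_{i\gamma}(F_{i\gamma}-F).\tag{1}$$
This is the replicator dynamics of any game with exact potential $F$. Along it, $\dot F=\sum x_{i\gamma}(F_{i\gamma}-F)^2$, which is positive except at fixed points. The *subsystems* $\Phi^A$ and $\Phi^B$ are the flows of (1) for $F=f$ and $F=g$.

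## 3 Analysis

### 3.1 Overview of the Proof

Each species moves back and forth along one orbit of its subsystem. Periodicity therefore reduces to showing that $f$ runs from $0$ to $1$ along almost every orbit of $\Phi^A$, and likewise for $g$.

In logarithmic coordinates, (1) preserves volume [11]. Trajectories that get stuck are squeezed into a polynomially thin region. This is a contradiction unless volume escapes through alleles that die out quickly.

Non-oscillation lets us classify each allele, once and for all, as dying quickly or not. Then either the trajectory is strongly unstable, which happens only on a null set, or the quickly dying alleles can be deleted and the volume argument applies.

### 3.2 Two Clocks and a Hamiltonian

The reduction to a planar conservative system is due to [20]. The time change below appears in [9] for gradient descent-ascent.

**Proposition 3.1.** *Suppose that neither $x_0$ nor $y_0$ is fixed by its subsystem. Put $\tilde f(\tau)=f(\Phi^A(x_0,\tau))$ and $\tilde g(\sigma)=g(\Phi^B(y_0,\sigma))$. Then $(x_0,y_0)$ is periodic if and only if $p\in\tilde f(\mathbb R)$ and $q\in\tilde g(\mathbb R)$.*

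*Proof.* The orbit is $(\Phi^A(x_0,\tau),\Phi^B(y_0,\sigma))$, where
$$\dot\tau=\alpha(\tilde g(\sigma)-q),\qquad\dot\sigma=-\alpha(\tilde f(\tau)-p),\qquad\tau(0)=\sigma(0)=0.\tag{2}$$
Both $\tilde f$ and $\tilde g$ have positive derivative, so the state determines $(\tau,\sigma)$. If $\tilde f$ omits $p$, then $\sigma$ is strictly monotone and the orbit is not periodic. The case where $\tilde g$ omits $q$ is symmetric.

Otherwise, the conserved function $\int_0^\tau(\tilde f-p)+\int_0^\sigma(\tilde g-q)$ is strictly convex and attains its minimum. The minimizer is a fixed point. Every other nonempty level set is a closed curve without fixed points. ∎

### 3.3 Gradient Trajectories Do Not Oscillate

*Definable* will mean globally subanalytic; see (B1). A curve is *tame* if every definable set eventually contains it or eventually misses it.

**Theorem 3.2.** *Let $G$ be real analytic near $x^*\in\mathbb R^n$. Every solution of $\dot x=\nabla G(x)$ that tends to $x^*$ as $t\to\infty$ is tame.*

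The proof is in Appendix A. To apply the theorem we use the classical substitution $z_{i\gamma}=2\sqrt{x_{i\gamma}}$ [2]. Let $\mathcal M$ be the product of the spheres $|z_i|=2$, and put $G(z)=F\big((z_{i\gamma}^2/|z_i|^2)_{i,\gamma}\big)$. On $\mathcal M$,
$$\frac{\partial G}{\partial z_{i\gamma}}=\frac{z_{i\gamma}}2(F_{i\gamma}-F),\qquad \frac{\partial^2G}{\partial z_{i\gamma}^2}=\Big(\frac12-2x_{i\gamma}\Big)(F_{i\gamma}-F).\tag{3}$$
Thus (1) becomes $\dot z=\nabla G(z)$. By (B4), each trajectory converges at least at a polynomial rate. By Theorem 3.2, it is tame.

Fix an interior trajectory. By tameness, the germs $h(z(t))$ with $h$ definable form a field. This field is closed under differentiation, since $z(t)$ eventually stays in one cell on which $h$ is analytic. By (B5) it lies in a real closed Hardy field that also contains $t$ and every $\log x_{i\gamma}$. Any two germs of this field are eventually comparable, and its germs satisfy:

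- **(H1)** If $h$ is bounded, then $h^{(r)}=o(t^{-r})$ for all $r\ge1$. Indeed, $t\dot h$ has a limit, which must be $0$, and we can iterate.
- **(H2)** If $h=O(t^\varepsilon)$ for all $\varepsilon>0$, then $\dot h=O(t^{\varepsilon-1})$ for all $\varepsilon>0$. This follows by comparing $\dot h$ with $\pm t^{\varepsilon-1}$ and integrating.

### 3.4 Almost No Population Gets Stuck

Call a trajectory of (1) *stuck* if $F$ is nonconstant on the smallest face that contains its limit.

**Theorem 3.3.** *For every $F$, the initial conditions of stuck trajectories form a null set.*

It suffices to consider interior trajectories. Write $H(t)=D^2G(z(t))$ and $D=\sum_i|S_i|$.

An allele is *dormant* if $x_{i\gamma}\le\exp(-t^\delta)$ eventually, for some $\delta>0$. Otherwise it is *active*. By comparability, an active allele has $x_{i\gamma}\ge\exp(-t^\varepsilon)$ eventually, for every $\varepsilon>0$.

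A trajectory is *unstable* if the largest eigenvalue of $H(t)$ is eventually at least $t^{\delta-1}$, for some $\delta>0$.

**Lemma 3.4.** *The stuck interior trajectories without dormant alleles start in a null set.*

*Proof.* The semialgebraic function $G$ has finitely many critical values on $\mathcal M$. By countable additivity, we may therefore fix the limit value $c$, the smallest face $Q$ containing the limit, a rational $\beta>0$ and an integer $T$. With $\varepsilon=\beta/(2nD)$, we may assume that for $t\ge T$:

- the distance to the limit is at most $t^{-\beta}$;
- the alleles of $Q$ have frequency at least $1/T$;
- all alleles have frequency at least $\exp(-t^\varepsilon)$.

For each gene choose an allele $\gamma_i$ of $Q$, and put $\theta_{i\gamma}=\log(x_{i\gamma}/x_{i\gamma_i})$ for $\gamma\neq\gamma_i$. Then $\dot\theta_{i\gamma}=F_{i\gamma}-F_{i\gamma_i}$ does not depend on $\theta_i$. Hence the flow preserves Lebesgue measure in $\theta$.

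The coordinates belonging to $Q$ stay in a compact set. They determine a point $\hat x\in Q$ with $|F(\hat x)-c|=O(t^{-\beta})$. Since $F-c$ is a nonzero polynomial of degree at most $n$ on $Q$, (B6) confines these coordinates to a set of volume $O(t^{-\beta/n})$. Each other coordinate lies in an interval of length $O(t^\varepsilon)$. The conserved volume is thus $O(t^{D\varepsilon-\beta/n})$, so it is zero. ∎

**Lemma 3.5.** *The unstable interior trajectories start in a null set.*

*Proof.* Fix a rational $\delta\in(0,1)$ and integers $r>4/\delta$ and $T_0$. Let $\mathcal B$ be the set of initial points that are unstable with this $\delta$ and satisfy $|z^{(r)}(t)|\le t^{-r}$ for $t\ge T_0$. By (H1), it suffices to show that each such $\mathcal B$ is null.

Fix a trajectory $z$ from $\mathcal B$, and let $\lambda_1\ge\dots\ge\lambda_D$ be the eigenvalues of $H(t)$. Let $k$ be the first index with $\lambda_{k+1}\le\lambda_k/2$ eventually, or $D$ if there is none. Then $\lambda:=\lambda_k\ge2^{-D}t^{\delta-1}$ eventually. Let $\Pi(t)$ be the orthogonal projection for the top $k$ eigenvalues. By (H1), $\dot\Pi=o(1/t)$.

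Let $\tilde z$ be another trajectory from $\mathcal B$, and put $e=\tilde z-z$. While $|e|\le1/t$ we have $\dot e=(H+O(1/t))e$, and therefore
$$\tfrac d{dt}|\Pi e|\ge\lambda|\Pi e|-\tfrac Ct|e|,\qquad \tfrac d{dt}|e-\Pi e|\le\tfrac\lambda2|e-\Pi e|+\tfrac Ct|e|.$$
So there is a time $T\ge T_0$, depending only on $z$, after which the cone $|\Pi e|\ge|e-\Pi e|$ is preserved as long as $|e|\le1/t$. Inside the cone, $\frac d{dt}|\Pi e|\ge t^{\delta/2-1}|\Pi e|$.

Suppose that $e(T)\ne0$ is small and lies in the cone. Then $|e|$ first reaches $1/t$ at a finite time $t_*$, and $t_*\to\infty$ as $e(T)\to0$. With $h=t_*^{1-\delta/4}$,
$$|e(t_*-lh)|\le\sqrt2\,t_*^{-1}\exp(-t_*^{\delta/4})\qquad(1\le l\le r).$$
The $r$-th backward difference of $e$ at $t_*$ with step $h$ thus has norm at least $1/(2t_*)$. It is also at most $2h^r(t_*/2)^{-r}=O(t_*^{-r\delta/4})$. This is impossible for large $t_*$. Hence the time-$T$ image of $\mathcal B$ misses a truncated cone with vertex $z(T)$.

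This cone contains an open set of directions tangent to $\mathcal M$ when $T$ is large. To see this, let $\nu_i$ be the normal vector with $i$-th block $z_i$ and all other blocks zero. Differentiating $z_i\cdot\nabla_{z_i}G=0$ gives $|H\nu_i|\le|\dot z|=o(1/t)$, so $\Pi\nu_i\to0$.

Thus no point of $\mathcal B$ is a Lebesgue density point of $\mathcal B$, and $\mathcal B$ is null. ∎

**Lemma 3.6.** *The stuck interior trajectories that have a dormant allele and are not unstable start in a null set.*

*Proof.* Fix the set of dormant alleles, and write $z=(v,w)$ with $v$ active and $w$ dormant. Apply (H2) to $\log x_{i\gamma}$ for the active alleles. By (3), the block $D_v^2G$ has trace $O(t^{\varepsilon-1})$ for every $\varepsilon>0$. Its eigenvalues are eventually at most $t^{\varepsilon-1}$, so its norm is also $O(t^{\varepsilon-1})$.

Fix a rational $\delta\in(0,1)$, put $\varepsilon=\delta/2$, and let $T$ be a large integer. It suffices to treat the trajectories with
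$$|w(t)|\le \exp(-t^\delta),\qquad\|D_v^2G(z(t))\|\le t^{\varepsilon-1}\qquad(t\ge T).$$
Within distance $1/t$ of $z(t)$, we then have $\|D^2_vG\|\le2t^{\varepsilon-1}$.

Put $\Lambda(t)=\exp(3t^\varepsilon/\varepsilon)$. Let $\eta(t)$ stand for any bound of the form $C\exp(-\kappa t^\delta)$, with constants depending only on $F$ and $\delta$. Such bounds are stable under multiplication by $t$ or $\Lambda$, and under integration from $t$ to $\infty$.

*Shadowing.* Take the solution of $\dot{\bar v}=\nabla_vG(\bar v,0)$ that agrees with $v$ at a time $t_1$. By Gronwall's inequality, run backwards, on $[T,t_1]$ we have
$$|\bar v-v|\le C\int_t^\infty\Lambda|w|\le\eta(t).$$
Let $t_1\to\infty$ along a subsequence. We obtain a solution $\bar v$ on $[T,\infty)$ with $|\bar v-v|\le\eta$. Its block norms are conserved, so they equal $2$.

Thus $\bar v$ is an interior trajectory of the game restricted to the active alleles. It is stuck and has no dormant allele. By Lemma 3.4, $\bar v(T)$ lies in a fixed null subset $\mathcal Z$ of that face.

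*The shadow has a Lipschitz inverse.* Take two of our trajectories with $w_1(T)=w_2(T)$ and $0<d:=|v_1(T)-v_2(T)|<1/(2T)$. Let $t_*\le\infty$ be the first time at which $|v_1-v_2|=1/(2t)$.

Put $\ell=|\log w_1-\log w_2|$, with logarithms taken coordinatewise. Then $|w_1-w_2|\le \exp(-t^\delta)\ell$. Before $t_*$,
$$\tfrac d{dt}|v_1-v_2|\le2t^{\varepsilon-1}|v_1-v_2|+C\exp(-t^\delta)\ell,\qquad\dot\ell\le C\big(|v_1-v_2|+\exp(-t^\delta)\ell\big).$$
So $Y=|v_1-v_2|+\exp(-t^\delta/2)\ell$ satisfies $\dot Y\le3t^{\varepsilon-1}Y$. This gives $|v_1-v_2|\le\Lambda d$ and $|w_1-w_2|\le\eta d$.

Let $e=(v_1-v_2)-(\bar v_1-\bar v_2)$, so that $|e|\le\eta$. The averages of $D^2G$ over the segments $[z_1,z_2]$ and $[(\bar v_1,0),(\bar v_2,0)]$ differ by at most $\eta$. Hence $|\dot e|\le2t^{\varepsilon-1}|e|+\eta d$. For large $T$ it follows that
$$|e(T)|\le\Lambda(t)|e(t)|+d/4\qquad\text{for all finite }t\in[T,t_*].$$
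If $t_*=\infty$, the first term tends to $0$. Otherwise $1\le2t_*\Lambda(t_*)d$, so at $t_*$ the first term is at most $\eta(t_*)d\le d/4$. In both cases $|\bar v_1(T)-\bar v_2(T)|\ge d/2$.

On each slice $\{w=\text{const}\}$ of $\mathcal M$, our points $z(T)$ therefore form, locally, a Lipschitz image of a subset of $\mathcal Z$. The slice and the face have the same dimension, so this image is null in the slice. Fubini's theorem finishes the proof. ∎

Lemmas 3.4–3.6 together prove Theorem 3.3.

### 3.5 Periodicity without Genericity

**Theorem 3.7.** *Let $f$ and $g$ be nonconstant. There are null sets $\mathcal N_f$ and $\mathcal N_g$, independent of $U$, such that every $(x_0,y_0)$ with $x_0\notin\mathcal N_f$ and $y_0\notin\mathcal N_g$ lies on an interior periodic orbit of $\Phi$. For each $U$, the periodic points contain an open set of full measure.*

*Proof.* Let $\mathcal N_f$ consist of the boundary together with the points that are stuck for $F=f$ or for $F=-f$. It is null by Theorem 3.3. Define $\mathcal N_g$ in the same way.

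If $f$ is constant on a face, its value there is $0$ or $1$. So for $x_0\notin\mathcal N_f$, both limits $\tilde f(\pm\infty)$ lie in $\{0,1\}$. The function $\tilde f$ is nondecreasing and $0<f(x_0)<1$, so its range is $(0,1)$. The same holds for $\tilde g$, and Proposition 3.1 applies.

Finally, it is an open condition that $\tilde f-p$ and $\tilde g-q$ each take both signs. ∎

If $f$ is constant, then $x$ does not move and $y$ follows its subsystem at a constant nonzero rate. The only periodic orbits are then fixed points.

The exceptional set can contain interior points. For the XOR of two genes, the diagonal $x_1=x_2$ is invariant and $f\le\frac12$ on it. When $p\ge\frac12$, Proposition 3.1 gives non-periodic orbits there.

## 4 Time Averages, Equilibria and Utility

The time-average results of [20] now hold for almost every initial condition. They also extend to many alleles, where correlated equilibrium is a stronger notion than coarse correlated equilibrium.

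**Theorem 4.1.** *On each orbit of Theorem 3.7, the time averages of $f$, $g$ and $u$ are $p$, $q$ and $\operatorname{val}(U)$. The time-averaged distribution of play is a correlated equilibrium of the game between the genes.*

*Proof.* By (2), for every continuous $h$, integration over one period gives
$$\oint h(\tau)\,\alpha(g-q)\,dt=\oint h(\tau)\,d\tau=0.$$
The choices $h=1$ and $h=\tilde f-p$ give the averages of $g$ and $u$. The choice $h=x_{i\gamma}(f_{i\gamma'}-f_{i\gamma})$ shows that gene $i$ gains exactly zero by playing $\gamma'$ whenever it is told to play $\gamma$. The same argument with $\sigma$ gives the average of $f$ and handles species $B$. ∎

## 5 Discussion

In this model, two competing phenotypes keep every allele of both species bounded away from extinction, from almost every start. This holds however the genes determine the phenotype.

Theorem 3.3 also applies to the single-species setting of [16], in continuous time and with an infinite population. From almost every initial population, the fraction that satisfies a given satisfiable Boolean function tends to $1$.

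Our proof gives no bound on the periods or on the smallest allele frequency along an orbit. It also does not determine the dimension of the exceptional set.

## References

[1] E. M. Achour, U. L. Hryniewicz, M. Westdickenberg. Avoidance of non-strict saddle points by blow-up. arXiv:2511.23268.

[2] E. Akin. *The Geometry of Population Genetics*. Springer, 1979.

[3] A. Carbery, J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.* 8, 2001.

[4] D. D'Acunto, K. Kurdyka. Bounding the length of gradient trajectories. *Ann. Polon. Math.* 127, 2021.

[5] A. Daniilidis, D. Drusvyatskiy. Sweeping by a tame process. *Ann. Inst. Fourier* 67, 2017.

[6] T. Do, A. Jentzen, B. Kuckuck. On the gradient conjecture at infinity: Finite spherical length for gradient trajectories of definable potentials. arXiv:2610.29211.

[7] L. van den Dries. *Tame Topology and O-minimal Structures*. Cambridge University Press, 1998.

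[8] L. van den Dries, C. Miller. Geometric categories and o-minimal structures. *Duke Math. J.* 84, 1996.

[9] L. Flokas, E. V. Vlatakis-Gkaragkounis, G. Piliouras. Poincaré recurrence, cycles and spurious equilibria in gradient-descent-ascent for non-convex non-concave zero-sum games. *NeurIPS*, 2019.

[10] V. Grandjean, F. Sanz. On restricted analytic gradients on analytic isolated surface singularities. *J. Differential Equations* 255, 2013.

[11] J. Hofbauer, K. Sigmund. *Evolutionary Games and Population Dynamics*. Cambridge University Press, 1998.

[12] R. Kleinberg, G. Piliouras, É. Tardos. Multiplicative updates outperform generic no-regret learning in congestion games. *STOC*, 2009.

[13] K. Kurdyka. On gradients of functions definable in o-minimal structures. *Ann. Inst. Fourier* 48, 1998.

[14] K. Kurdyka, T. Mostowski, A. Parusiński. Proof of the gradient conjecture of R. Thom. *Ann. of Math.* 152, 2000.

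[15] J.-M. Lion, J.-P. Rolin. Théorème de préparation pour les fonctions logarithmico-exponentielles. *Ann. Inst. Fourier* 47, 1997.

[16] A. Livnat, C. Papadimitriou, A. Rubinstein, G. Valiant, A. Wan. Satisfiability and evolution. *FOCS*, 2014.

[17] S. Łojasiewicz. Sur les trajectoires du gradient d'une fonction analytique. *Seminari di Geometria 1982–1983*, Bologna, 1984.

[18] R. Mehta, I. Panageas, G. Piliouras. Natural selection as an inhibitor of genetic diversity. *ITCS*, 2015.

[19] A. Parusiński. Lipschitz stratification of subanalytic sets. *Ann. Sci. École Norm. Sup.* 27, 1994.

[20] G. Piliouras, L. J. Schulman. Learning dynamics and the co-evolution of competing sexual species. arXiv:1711.06879.

[21] Y. Rabani, L. J. Schulman, A. Sinclair. Diversity in evolutionary dynamics. arXiv:2406.03938.

[22] M. Rosenlicht. Hardy fields. *J. Math. Anal. Appl.* 93, 1983.

[23] F. Sanz. Non oscillating solutions of analytic gradient vector fields. *Ann. Inst. Fourier* 48, 1998.

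## A Proof of Theorem 3.2

The notation here is independent of the main text. We restrict $G$ to a compact box around $x^*$, which makes it definable.

We approximate $x(t)$ by tame curves on definable manifolds of increasing dimension. The main step shows that the distance to such a manifold is tame and that the direction of approach converges. For a manifold of dimension zero, this is the theorem of [14], from which we take the idea of a bounded control function. We also use the curve of points of least gradient [4, 13], and bounds on the speed of definable level sets in the spirit of [5].

### A.1 Types and Negligible Errors

A *type* $\mathfrak p$ in $\mathbb R^k$ is an ultrafilter of definable sets. It is *generic* if all its members have nonempty interior. "Near $\mathfrak p$" means on some open member.

For generic $\mathfrak p$, the germs near $\mathfrak p$ of definable functions form an ordered field $L$. Its elements are analytic near $\mathfrak p$, so they have gradients in $L^k$. A first-order statement holds in $L$ exactly when it holds near $\mathfrak p$; see (B2).

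In $L$, we write $\psi=O(\chi)$ if $|\psi|\le C|\chi|$ for some real $C>0$. We write $\psi=o(\chi)$ if this holds for every real $C>0$. *Bounded* means $O(1)$. Every bounded element is a real number plus $o(1)$.

A tame curve $\xi(t)$ has a type, consisting of the definable sets that eventually contain it. We call the curve generic if its type is generic, and we then identify $\psi\in L$ with $\psi(\xi(t))$. In particular, bounded elements converge as $t\to\infty$.

For an open member $U$, put $\rho_U(\xi)=\min\{1,\operatorname{dist}(\xi,\mathbb R^k\setminus U)\}$. A function of $t$ is *negligible* for $\xi$ if it is $o(\rho_U(\xi(t)))$ for every such $U$. For $k=0$, this means that it tends to zero.

**Lemma A.1.** *For each $\psi\in L$, there is an open member $U$ on which $|\nabla\psi|\le C|\psi|/\rho_U$.*

*Proof.* Fix a coordinate $i$. By (B3), on some open member $U$ the function $|\psi|$ is within a constant factor of $|A|\,|\xi_i-\theta|^r$. Here $A$ and $\theta$ do not depend on $\xi_i$, and $\xi_i\ne\theta$ on $U$. Shrink $U$ so that $\partial_i\psi$ and $\partial_i^2\psi$ have constant signs.

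Consider the segment centered at $\xi$ in direction $i$, of half-length $\rho_U(\xi)/2$. Since $|\xi_i-\theta|\ge\rho_U(\xi)$, we have $|\psi|\le C|\psi(\xi)|$ on this segment. On one of its halves, $|\partial_i\psi|\ge|\partial_i\psi(\xi)|$. Integrate over that half, and then intersect the sets $U$ obtained for the different $i$. ∎

It follows that every nonzero $\psi\in L$ changes by a factor $1+o(1)$ over negligible distances. It also follows that a negligible element of $L$ has gradient $o(1)$. Since $\rho_U$ is 1-Lipschitz, a curve at negligible distance from $\xi$ has the same type and the same negligible functions.

### A.2 A Lyapunov Function for Motion across a Tube

Let $\mathfrak p$ be a generic type in $\mathbb R^k$, with $k\ge1$. Let $V$ be a closed ball or a sphere. On a sphere, derivatives are taken tangentially.

A *chart* is a definable analytic map
$$X(\xi,v)=\gamma(\xi)+a(\xi)Y(\xi,v)\qquad(\xi\text{ near }\mathfrak p,\ v\in V)$$
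into the domain of $G$, with the following properties.

- **(C1)** We have $a>0$, and $a|\nabla\psi|=O(\psi)$ for every $\psi\in L$.
- **(C2)** The map $Y$ is bounded. With $J=D_vY$, the matrices $J^TJ$ and $g=D\gamma^TD\gamma+\nabla a\nabla a^T$ are bounded and have bounded inverses.
- **(C3)** We have $D\gamma^TY=\frac12(1-|Y|^2)\nabla a$.

Put $P=G\circ X$. An *arc* is an analytic curve $(\xi(t),v(t))$, $t_1\le t\le t_2$, whose image under $X$ solves $\dot x=\nabla G(x)$.

**Proposition A.2.** *For every chart there are an open member $U$, definable functions $b_1<\dots<b_r$ on $U$, definable vector fields $\zeta^0,\dots,\zeta^r$ on $U$, and a bounded definable function $\Psi(\xi,q)$ on $U\times\mathbb R$, nondecreasing in $q$, with the following property. Along every arc over $U$, the* band *$\iota=\#\{i:P\ge b_i(\xi)\}$ is nondecreasing, and*
$$\int_{t_1}^{t_2}\Big(|\dot v|+\frac{|\dot\xi-\zeta^\iota(\xi)|}{a}\Big)dt\ \le\ \Psi(\xi,P)\Big|_{t_1}^{t_2}.$$

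*Proof.* Put $S=|\nabla_vP|/a^2$. We prove estimates over $L$ and transfer them to an open member $U$, which we shrink finitely many times. Along arcs, $o(1)$ denotes a factor that can be made as small as we wish by shrinking $U$.

**Step 1: uniformity.** A point $v\in V(L)$ is the germ of a definable map $\xi\mapsto v(\xi)\in V$. If $d_\xi$ denotes the differential at fixed $v$, the chain rule reads
$$d[W(\xi,v(\xi))]=d_\xi W+\nabla_vW\cdot dv.\tag{A1}$$
Let $m$ be a finite tuple of bounded elements of $L$. Applying (C1) to each entry minus its real limit gives $a|Dm|=o(1)$.

Call a covector $\omega$ over $L$ *short* if there are such a tuple $m$ and a real $C$ with $|\omega(h)|\le C|Dm\,h|$ for all $h\in L^k$. Sums and bounded multiples of short covectors are short. We need two principles.

**(U1)** *A definable set of bounded elements of $L$ has a real bound.* Indeed, it is a finite union of points and intervals. Since $L$ has unbounded elements, all the endpoints must be bounded.

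**(U2)** *For a definable set of short covectors, a single $m$ and a single $C$ suffice.* Indeed, all members have norm at most $1/a$. So the absolute determinants of tuples of members, computed in their span, have a supremum in $L$. Choose a basis among the members that attains at least half of it. By Cramer's rule, every member is a combination of this basis with coefficients at most $2$ in absolute value.

**Step 2: equations of motion.** Put $T=D\gamma+Y\nabla a^T$ and $K=D_\xi Y$. Along an arc,
$$\nabla G=\dot x=(T+aK)\dot\xi+aJ\dot v.$$
Condition (C3), its derivative in $v$, and its derivative in $\xi$ give respectively
$$T^TT=g,\qquad T^TJ=0,\qquad T^TK=\tfrac12(1-|Y|^2)D^2a-\langle Y,D^2\gamma\rangle.$$
In particular, $T^TK$ is symmetric. Therefore
$$\nabla_vP=a^2J^T(J\dot v+K\dot\xi),\qquad\nabla_\xi P=g\dot\xi+2aT^TK\dot\xi+a^2K^T(K\dot\xi+J\dot v).$$
By (A1), the rows of $K$ are short at every $v\in V(L)$. By (U2), there is a tuple $m$ with $|K\dot\xi|\le C|\dot m|$, and $a|K|=o(1)$ uniformly in $v$. Hence
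$$|\dot v|\le C(S+|\dot m|),\quad\ \nabla_vP\cdot\dot v\ge a^2S(\kappa S-C|\dot m|),\quad\ |\dot\xi-g^{-1}\nabla_\xi P|\le Ca(S+|\dot m|).\tag{A2}$$
These inequalities remain true when $m$ is enlarged.

Fix $c\in L$. At each $v\in V(L)$, (A1) and (C1) give $|\nabla_\xi P-\nabla c|=O(|P-c|/a+aS)$. The constant is uniform in $v$ by (U1). So
$$|\dot\xi-g^{-1}\nabla c|\le C\big(|P-c|/a+aS+a|\dot m|\big).\tag{A3}$$
On the level set $P=c$, (A1) shows that $d_\xi P-dc$ is $a^2S$ times a short covector. By (U2), after enlarging $m$ in a way that depends on $c$,
$$\tfrac d{dt}(P-c)\ge a^2S(\kappa S-C|\dot m|)\qquad\text{whenever }P=c.\tag{A4}$$
In the same way, after one more enlargement, whenever $P(v_1)=P(v_2)$ we have
$$|(d_\xi P(v_1)-d_\xi P(v_2))h|\le Ca^2\big(S(v_1)+S(v_2)\big)|Dm\,h|.\tag{A5}$$

**Step 3: special levels.** Work over $L$. For $q\in I=P(V(L))$, let $s(q)$ be the minimum of $S$ on $\{P=q\}$. Choose a minimizer $v(q)$ definably. Differentiating $P(v(q))=q$ gives $a^2s(q)\,|\partial_qv(q)|\ge1$ for all but finitely many $q\in I$.

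Let $\Psi_0(q)$ be the sum of the variations of the coordinates of $v(\cdot)$ up to $q$, ignoring jumps. By the monotonicity theorem, $\Psi_0$ is definable and bounded. It is also continuous and nondecreasing, and $a^2s\,\partial_qΨ_0\ge1$ on $I$ outside a finite set.

Choose *special levels* $c_1<\dots<c_l$ that include this finite set and the boundary of $I$. Choose them so that, between consecutive special levels, $\Psi_0$ is analytic in $(\xi,q)$ and $\partial_q\Psi_0$ is monotone in $q$. This monotonicity gives $\partial_q\Psi_0(q)\min_i|q-c_i|\le C$ for nonspecial $q\in I$. Thus
$$\min_i|P-c_i|\le Ca^2S.\tag{A6}$$

Let $W=\Psi_0(\xi,P)$. Away from the special levels, $a^2S\,\partial_q\Psi_0\ge1$, so (A1) shows that $d_\xi W/(a^2S\,\partial_q\Psi_0)$ is short. By (U2) and (A2), after enlarging $m$, we have there
$$\dot W\ge(a^2S\,\partial_q\Psi_0)(\kappa S-C|\dot m|).\tag{A7}$$
We now fix $m$ so that (A2), (A5) and (A7) hold, and so that (A4) holds for every midpoint $(c_i+c_{i+1})/2$.

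**Step 4: barriers.** Put
$$\zeta_i=g^{-1}\nabla c_i,\qquad N_i=|Dm\,\zeta_i|,\qquad\Delta_i=(c_{i+1}-c_i)/a^2.$$
Call the $i$-th midpoint a *barrier* if $N_i=o(\Delta_i)$. Let $b_1<\dots<b_r$ be the barriers.

When $P$ equals the $i$-th midpoint, (A6) gives $\Delta_i\le CS$. Then (A3) for $c_i$ gives $|\dot m|\le2N_i+o(S)$. At a barrier, therefore, $S>0$ and $|\dot m|=o(S)$. By (A4), arcs cross barriers only upwards.

If the $i$-th midpoint is not a barrier, then $\Delta_i=O(N_i)$. By (C1), $|\zeta_{i+1}-\zeta_i|=O(aN_i)$, and so $N_{i+1}=(1+o(1))N_i$.

Fix a band, and let $\zeta=\zeta_i$ and $N=N_i$ for one of the special levels in it. This $\zeta$ is the vector field $\zeta^\iota$ of the statement. Apply (A3) and (A6) to a nearest special level, which can be chosen in the band. This gives $|\dot\xi-\zeta|\le Ca(S+N+|\dot m|)$. Since $a|Dm|=o(1)$, within the band we have
$$|\dot m|\le2N+o(S),\qquad|\dot v|+|\dot\xi-\zeta|/a\le C(S+N).\tag{A8}$$

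**Step 5: the Lyapunov function of a band.** Take a large real $C_0$. Call $q\in I$ *fast* if $s(q)\ge C_0N$, and *slow* otherwise. Cut the $q$-line at finitely many levels, including the special ones, into intervals that are fast, slow, or disjoint from $I$. On a slow interval $\partial_q\Psi_0\ge1/(C_0a^2N)$, so its length is $O(a^2N)$.

Let $\Psi_1(q)$ be the continuous function that vanishes below $c_1$ and has derivative $\partial_q\Psi_0$ on fast intervals, $1/(a^2N)$ on slow intervals, and $0$ elsewhere. It is definable, bounded and nondecreasing. We claim that for some bounded tuple $\mu\supset m$, almost everywhere along arcs in the band,
$$\tfrac d{dt}\Psi_1(\xi,P)\ge\kappa S-C(N+|\dot\mu|).\tag{A9}$$

*Fast intervals.* Here $\Psi_1-\Psi_0$ is a bounded element of $L$, which we put in $\mu$. Since $S\ge C_0N$, (A7) and (A8) give (A9).

*Slow intervals.* Let $q_1$ be the left endpoint. Up to a bounded element, which we put in $\mu$, the function $\Psi_1(\xi,P)$ equals $W_1=(P-q_1)/(a^2N)$. At the points $v(q)$, both $W_1$ and $|\nabla_vW_1|=s(q)/N$ are bounded. By (A1), $d_\xi W_1$ is short at these points, and by (U2) one tuple $\mu$ serves for all of them.

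For any $v$ at level $q$,
$$d_\xi W_1(v)-d_\xi W_1(v(q))=\frac{d_\xi P(v)-d_\xi P(v(q))}{a^2N}.$$
Using (A2), (A5), (A8) and $s(q)\le S$, we obtain
$$\dot W_1\ge\frac SN(\kappa S-C|\dot m|)-C|\dot\mu|\ge\frac{\kappa S^2}{2N}-CS-C|\dot\mu|\ge S-CN-C|\dot\mu|.$$

*Cutting levels.* By analyticity, an arc either meets a cutting level $c$ finitely often or lies in it. Put $\Psi_1(c)$ in $\mu$, together with the tuple needed in (A4) for $c$. If the arc lies in the level, (A4) gives $S\le C|\dot\mu|$, and (A9) follows. This proves the claim.

It remains to absorb the error term in (A9). Each $\nabla\mu_j\cdot\zeta$ is an element of $L$, so it has a fixed sign near $\mathfrak p$. Let $M=\sum_j\pm\mu_j$ with these signs. By (A8), $\dot\mu=D\mu\,\zeta+o(S+N)$. As $\mu\supset m$, this gives
$$\dot M\ge\tfrac12(N+|\dot\mu|)-o(S+N).$$
So $\Psi_1+CM$ is bounded and, for large $C$, has derivative at least $\kappa(S+N)$. By (A8), a constant multiple of it satisfies the required inequality within the band.

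Define $\Psi$ band by band in this way, and add a large multiple of $\iota$. Then $\Psi$ jumps upwards at every barrier, which completes the proof. ∎

### A.3 Spines, Polar Coordinates and Caps

We say that $x(t)$ has a *spine of dimension $j$* if, after an orthogonal change of coordinates, $x=(y,z)\in\mathbb R^j\times\mathbb R^d$ and:

- $y(t)$ is tame and generic, with field $L$;
- some $\varphi\in L^d$ with $D\varphi=o(1)$ makes $z-\varphi(y)$ negligible for $y$.

The limit $x^*$ gives a spine of dimension $0$. If there is a spine of dimension $n$, then $x$ is tame.

**Lemma A.3.** *Let $\xi(t)$ be tame and generic in $\mathbb R^j$. Let $\Gamma$ be a definable map with $|D\Gamma\,h|\ge\kappa|h|$ near the type of $\xi$. If $x-\Gamma(\xi)$ is negligible for $\xi$, then $x$ has a spine of dimension $j$.*

*Proof.* The orthogonal projection onto the image of $D\Gamma$ is bounded, so it converges. Rotate the limiting image to $\mathbb R^j\times0$, and write $\Gamma=(\Gamma_1,\Gamma_2)$.

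Near the type, $|D\Gamma_1h|\ge\kappa|h|/2$. Thus $\Gamma_1$ has finite fibers, and it is injective on a smaller open member. So $y_0=\Gamma_1(\xi)$ is tame and generic. Lifting line segments through $\Gamma_1$ shows that $\rho_{\Gamma_1(U)}(y_0)\ge\kappa\rho_U(\xi)$ for all sufficiently small open members $U$. Hence functions negligible for $\xi$ are negligible for $y_0$.

Now $y-y_0$ is negligible, and $\varphi=\Gamma_2\circ\Gamma_1^{-1}$ has derivative $o(1)$. So $y$ and $\varphi$ have the required properties. ∎

Fix a spine with $d\ge1$. Call $\varphi\in L^d$ a *center* if $z-\varphi(y)$ is negligible. Two centers differ by a negligible element, so every center has $D\varphi=o(1)$.

Given a center, put $\gamma(\xi)=(\xi,\varphi(\xi))$. Let $E(\xi)=\binom0I+o(1)$ be a definable $n\times d$ matrix whose columns form an orthonormal basis of the normal space of this graph.

**Polar coordinates.** Apply Lemma A.1 to the entries of $E-\binom0I$. For a suitable $U$, the derivative of $(\xi,w)\mapsto\gamma(\xi)+E(\xi)w$ is within $\frac12$ of the identity on the ball of radius $\rho_U(y)/2$ about $(y,0)$. At negligible distances from $(y,0)$, it is $I+o(1)$. By the inverse function theorem, for large $t$ there is a unique $(\xi,w)$ in this ball with $x=\gamma(\xi)+E(\xi)w$. It depends analytically on $t$, and
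$$\xi-y=o(|w|),\qquad w=z-\varphi(y)+o(|w|).$$

**Caps.** Let $a\in L$ be positive and negligible. This forces $j\ge1$. Put $e=D\gamma(D\gamma^TD\gamma)^{-1}\nabla a$, which is $o(1)$. For $|v|\le2$, let
$$Y=Ev+\lambda e,\qquad\text{where}\quad2\lambda+\lambda^2|e|^2=1-|v|^2$$
and $\lambda$ is the root near $(1-|v|^2)/2$.

Then $X=\gamma+aY$ is a chart over the type of $y$. Lemma A.1 gives (C1). The relations $J=E+o(1)$ and $g=I+o(1)$ give (C2). Finally, $D\gamma^TY=\lambda\nabla a$ and $1-|Y|^2=2\lambda$, which is (C3). We call this the *cap chart of radius $a$*.

In the variables $(\xi,a(y)v)$, the map $X$ has derivative $I+o(1)$ on the region $|\xi-y|\le a(y)$, $|v|\le2$. So whenever $t$ is large and $|z-\varphi(y)|\le\frac32a$, the point $x(t)$ has unique cap coordinates in this region. They depend analytically on $t$, and
$$v=(z-\varphi(y))/a+o(1).$$
When $|v|=1$ we have $Y=Ev$. Hence, **at times when $|w|=a(\xi)$, the polar and cap coordinates have exactly the same base point $\xi$.**

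### A.4 Raising the Dimension of a Spine

Suppose that $x$ is not tame. Take a spine of the largest possible dimension $j$, so that $j<n$. We will construct a larger one. Define the set of achievable accuracies
$$\mathcal A=\{a\in L_{>0}:\ |z-\varphi(y)|\le a\text{ eventually, for some }\varphi\in L^d\}.$$
It is upward closed and contains every $\rho_U$.

**Step 1: $\mathcal A$ is closed under positive real multiples.** Let $a\in\mathcal A$. If $a$ is not negligible, then $\rho_U=O(a)$ for some $U$, and every center has error $o(a)$.

If $a$ is negligible, take a center with error at most $a$, and use its cap chart of radius $a$. By Proposition A.2, $v(t)$ has finite length, so it has a limit $v^*\in\mathbb R^d$. Then $\varphi+av^*$ has error $o(a)$.

**Step 2: there is a best center.** Call a function of $t$ *small* if it is $o(a)$ for all $a\in\mathcal A$. Small functions are negligible for $y$. We claim that some center has small error. If $\mathcal A$ has no negligible element, every center does. So assume that it has one.

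Append to $y$ a maximal set of coordinates of $z$ subject to two conditions: the resulting curve $\hat y$ is tame and generic, and all small functions are negligible for $\hat y$. Let $\hat L\supset L$ be its field. Suppose that for some remaining coordinate $z_i$, no $b\in\hat L$ makes $z_i-b$ small.

Given $b\in\hat L$, Step 1 provides a negligible $a\in\mathcal A$ with $|z_i-b|>3a$ at arbitrarily late times. Take a center $\varphi$ with error at most $a$. Then $|\varphi_i-b|>2a$ at arbitrarily late times. Both sides lie in $\hat L$, so this holds eventually. Hence $z_i-b$ eventually has a fixed nonzero sign. By cell decomposition, $(\hat y,z_i)$ is tame and generic.

Apply the same argument, with one $a$, to both walls of a cell. It shows that every member of the new type contains a set
$$\{\hat y\in U,\ |z_i-\varphi_i(y)|<2a(y)\},$$
where the curve satisfies $|z_i-\varphi_i|\le a$. The gradients of $\varphi_i$ and $a$ are $o(1)$. So the distance from the curve to the complement of this set is at least $\kappa\min\{a,\rho_{U'}(\hat y)\}$, for some open member $U'$. Thus small functions are negligible for $(\hat y,z_i)$, contradicting the choice of $\hat y$.

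Every remaining coordinate is therefore within a small error of an element of $\hat L$. Lemma A.3, applied to the graph of these elements, gives a spine of dimension $\dim\hat y$. By maximality of $j$ we have $\hat y=y$, which proves the claim.

From now on, fix a center with small error. Let $(\xi,w)$ be the polar coordinates, and put $R=|w|$. We evaluate elements of $L$ along $\xi(t)$, which has the same type as $y(t)$. By the choice of center and Step 1,
$$R=o(a)\ \text{ if }a\in\mathcal A,\qquad\limsup R/a=\infty\ \text{ if }a\in L_{>0}\setminus\mathcal A.\tag{A10}$$

**Step 3: the polar chart.** Consider the sets
$$\{(\xi,R):\ \xi\in U,\ a^-(\xi)<R<a^+(\xi)\},$$
where $U$ is an open member of the type of $y$, $a^+\in\mathcal A$, and $0\le a^-\notin\mathcal A$. By cell decomposition, they generate a generic type $\mathfrak p$ in $\mathbb R^{j+1}$.

Fix one such set. By Lemma A.1, the functions $a^\pm$ change by at most a factor $2$ over distances $\kappa\rho_{U'}(\xi)$, for some open member $U'\subset U$ and some $\kappa<1$. Near $\mathfrak p$ we have $R<\kappa\rho_{U'}$ and $4a^-<R<a^+/4$. So the set contains the ball of radius $R/2$ about $(\xi,R)$. Hence
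$$R=O(\rho_{\mathcal U})\qquad\text{for every open }\mathcal U\in\mathfrak p.\tag{A11}$$

It follows that $\gamma(\xi)+R\,E(\xi)v$, with $|v|=1$, is a chart over $\mathfrak p$ with base variables $(\xi,R)$ and scale $R$. Lemma A.1 and (A11) give (C1). Condition (C2) is clear, and both sides of (C3) vanish.

Apply Proposition A.2 to this chart. We may take its domain to be one of the generating sets, with walls $a^\pm$. By (A10), $R(t)<a^+$ eventually. We must still prove that the trajectory stays above every lower wall.

**Step 4: if $a\in L_{>0}\setminus\mathcal A$, then $R>a$ eventually.** We may assume that $a\ge2a^-$. The element $a$ is negligible, since it lies below every positive real multiple of every $\rho_U$. Let $\Psi^{\rm cap}$ be the function given by Proposition A.2 for the cap chart of radius $a$.

We first show that the polar band, observed at the times when $R\ge a$, is eventually nondecreasing. It cannot decrease while $R>a/2$. So consider a late excursion $[t_1,t_2]$ with $R=a$ at both ends, $R<a$ in between, and $R\le a/2$ at some time. The cap coordinate $v$ travels a distance of at least $\frac13$. Hence $\Psi^{\rm cap}$ increases by at least $\frac13$.

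Suppose that the polar band is lower at $t_2$ than at $t_1$. Then for some polar barrier $b$, we have $G(x)\ge b(\xi,a(\xi))$ at $t_1$ and $G(x)<b(\xi,a(\xi))$ at $t_2$. At both times the two charts have the same base point $\xi$. Since $\Psi^{\rm cap}$ is nondecreasing in $q$, the function
$$\psi(\xi)=\Psi^{\rm cap}\big(\xi,\,b(\xi,a(\xi))\big)$$
increases by at least $\frac13$ from $t_1$ to $t_2$. But $\psi$ is a bounded element of $L$, so it converges. This cannot happen at late times.

The band is therefore eventually constant on $\{t:R\ge a\}$. Let $\zeta$ be its vector field, and put $\nu(\xi,R)=\nabla\log(R/a)\cdot\zeta$. Since $R(t)$ is negligible, $|\nabla\log(R/a)|\le2/R$ along the trajectory. By Proposition A.2, there is a constant $C_1$ such that
$$\int\Big|\tfrac d{dt}\log(R/a)-\nu\Big|\,dt\le C_1$$
over every late interval on which $R\ge a$.

The function $r\mapsto\nu(\xi,ra)$ is definable over $L$, so its sign changes at only finitely many $r\in L$. Choose real numbers $1<r_1<r_2$ with $\log(r_2/r_1)>C_1$, such that $[r_1,r_2]$ contains none of these points. For large $t$, the sign of $\nu$ is then constant on $r_1\le R/a\le r_2$.

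So there is a direction in which $R/a$ cannot cross $[r_1,r_2]$ at late times. By (A10), $R/a>r_2$ at arbitrarily late times. It follows that $R/a>r_1$ eventually.

**Step 5: $R>0$ eventually.** This follows from Step 4 unless $\mathcal A=L_{>0}$. In that case, put $h(y,z)=\nabla_zG-D\varphi\,\nabla_yG$. This is the time derivative of $z-\varphi(y)$.

If $h(y,\varphi(y))=0$ in $L^d$, then the graph of $\varphi$ is locally invariant. By uniqueness of solutions, on a final interval either $R$ never vanishes or it vanishes identically. The second alternative would make $x$ tame.

Otherwise, some $h_i(y,\varphi(y))$ is nonzero in $L$. By continuity over $L$, the function $h_i$ keeps its sign on $|z-\varphi|\le a$ for some $a\in L_{>0}=\mathcal A$. Then $z_i-\varphi_i(y)$ is eventually strictly monotone, and hence eventually nonzero.

**Conclusion.** By (A10) and Steps 4 and 5, the curve $(\xi,R)$ is tame of type $\mathfrak p$. By Proposition A.2, $v=w/R$ has finite length, so it has a limit $v^*$.

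Put $\Gamma(\xi,R)=\gamma(\xi)+R\,E(\xi)v^*$. Its derivative tends to an isometric embedding. Moreover $x-\Gamma(\xi,R)=o(R)$, which is negligible for $(\xi,R)$ by (A11). Lemma A.3 gives a spine of dimension $j+1$, a contradiction. Hence $x$ is tame. ∎

## B Background on Definable Sets, Hardy Fields and Gradients

**(B1) O-minimality** [7, 8]. The globally subanalytic sets are those that are first-order definable from the real field and from analytic functions restricted to compact boxes. Definable subsets of $\mathbb R$ are finite unions of points and intervals. Definable functions of one variable are piecewise monotone. Finitely many definable sets and functions admit a common finite decomposition into analytic cells, on each of which the functions are analytic. Definable families have definable choice functions, and their finite fibers have bounded size. A definable function $\Psi(\xi,q)$ that is continuous in $q$ is jointly continuous over each cell of some partition of $\xi$-space.

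**(B2) Transfer.** By definable choice and the proof of Łoś's theorem, the germs of definable functions along a type form an elementary extension of this structure. That is, a first-order formula holds for given germs exactly when it holds pointwise on a member of the type. In particular, the finiteness, monotonicity and choice statements of (B1) hold over this extension.

**(B3) Preparation** [15, 19]. For a definable function $\psi(\xi',s)$, there is a finite partition into definable cells on each of which $\psi=A(\xi')\,|s-\theta(\xi')|^r\,u(\xi',s)$. Here $A$ and $\theta$ are definable, $r$ is rational, and $u$ lies between two positive constants.

**(B4) Łojasiewicz's theorem** [17]. A trajectory of an analytic gradient field that stays in a compact subset of the domain converges. Its distance to the limit is $O(t^{-\beta})$ for some $\beta>0$.

**(B5) Hardy fields** [22]. A Hardy field is a field of germs of real functions at $+\infty$ that is closed under differentiation. Each of its germs has an eventual sign and a limit in $[-\infty,\infty]$. It remains a Hardy field after adjoining a primitive of one of its elements, and after taking its real closure.

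**(B6) Sublevel sets** [3]. If $h$ is a nonzero polynomial of degree at most $n$ on a convex body, then the set $\{|h|\le\varepsilon\}$ has volume $O(\varepsilon^{1/n})$.
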